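\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sE}{\mathcal E}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\td}{td}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Cohomological dimension of hypersurface complements]{Cohomological dimension of hypersurface complements and a vanishing theorem for nef divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

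\begin{document}

\begin{abstract}
Let $Y$ be a nef effective Cartier divisor on a complex projective variety $X$. We compute the cohomological dimension of $X\setminus Y$ in terms of intersection numbers. The main tool extends the Kodaira--Akizuki--Nakano theorem: if $A$ is ample and $L$ is nef of numerical dimension $\nu$ on a projective $n$-fold, then $H^j(X,\Omega^p_X(A-L))=0$ for $p+j>n+\nu$. We also bound the cohomological dimension of Stein complements with arbitrary boundary, and we disprove a conjecture of H\"oring and Peternell on manifolds with trivial canonical class.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $X$ be a complex projective variety, let $Y\subset X$ be a hypersurface, and set $U:=X\setminus Y$. H\"oring and Peternell \cite[Problem 1.5]{HP21} ask for necessary and sufficient conditions for $U$ to be affine or Stein. These two properties differ. If $M$ is an abelian variety, the canonical extension $Z_M$ of Greb and Wong \cite{GW20} is a hypersurface complement that is Stein, but it is not an affine variety.

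The distance from affineness is measured by the \emph{cohomological dimension} $\cd(U)$. This is the least integer $q\ge 0$ such that $H^i(U,\sF)=0$ for all $i>q$ and all algebraic coherent sheaves $\sF$. By Serre's criterion, $U$ is affine exactly when $\cd(U)=0$. So the affine part of their question is the first case of the following problem, which goes back to Hartshorne \cite[Ch.III]{Har70}.

\begin{problem}\label{problem}
Compute $\cd(X\setminus Y)$ from the positivity of the divisor $Y$.
\end{problem}

If $Y$ is semiample, then $U$ is proper over an affine variety, and $\cd(U)$ is the largest dimension of a complete subvariety of $U$. This description breaks down for nef divisors. In the example above the boundary is nef and $Z_M$ contains no complete curve, yet $\cd(Z_M)=\dim M$.

For nef $Y$ the case $\cd(U)=0$ is settled by the theorems of Goodman \cite{Goo69} and Nakamaye \cite{Nak00,Bir17}, see Lemma \ref{lem:affine}. Upper bounds for $\cd(U)$ come from the theory of partially ample divisors \cite{Som78,Tot13,Ott12}. For open subsets of $\PP^n$ there is a topological formula due to Ogus \cite{Ogu73}.

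\subsection{Complements of nef divisors}

We solve Problem \ref{problem} for all nef divisors. The letter $\nu$ denotes the numerical dimension.

\begin{theorem}\label{thm:cd}
Let $X$ be a complex projective variety, and let $Y$ be a nef effective Cartier divisor on $X$. Then
$$
\cd(X\setminus Y)=\max_V\ \bigl(\dim V-\nu(Y|_V)\bigr),
$$
where $V$ runs through the subvarieties of $X$ that are not contained in $Y$.
\end{theorem}

No assumption is made on the singularities of $X$ or $Y$. If $Y|_V$ were semiample, the number $\dim V-\nu(Y|_V)$ would be the dimension of the general fibre of the associated morphism. The theorem says that coherent cohomology detects these fibres even when they do not exist.

\subsection{Vanishing theorems}

The harder half of Theorem \ref{thm:cd} is the lower bound. One has to produce cohomology classes on $X$ that survive when poles of arbitrary order along $Y$ are allowed. We obtain them from a vanishing theorem which holds for every nef class, effective or not.

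\begin{theorem}\label{thm:vanishing}
Let $X$ be a projective manifold of dimension $n$, and let $M$ be a line bundle on $X$. Assume that $M\equiv A-L$, where $A$ is an ample and $L$ a nef $\R$-divisor. Then
$$
H^j(X,\Omega^p_X\otimes M)=0\qquad\text{for }\ p+j>n+\nu(L).
$$
In particular $H^j(X,K_X\otimes M)=0$ for $j>\nu(L)$.
\end{theorem}

For $L=0$ this is the theorem of Kodaira, Akizuki and Nakano. If $L$ is the pull-back of an ample divisor by a morphism, the last assertion follows from relative Kodaira vanishing and the Leray spectral sequence. The point is that no morphism is needed, and that $L$ may be arbitrarily large compared with $A$. The bound $\nu(L)$ is optimal for every nef Cartier divisor (Proposition \ref{prop:growth}). As consequences we obtain a Lefschetz theorem for the cohomology of nef line bundles and an extension of Fujita's vanishing theorem (Corollaries \ref{cor:lefschetz} and \ref{cor:fujita}).

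The same method gives a vanishing criterion of Nakai--Moishezon type.

\begin{theorem}\label{thm:nakai}
Let $X$ be a projective manifold of dimension $n$, and let $1\le k\le n$. Let $M\equiv P-N$ be a line bundle, where $P$ and $N$ are ample $\R$-divisors. Assume that
\begin{equation}\label{star}
P^d\cdot V>\binom dk\,P^{d-k}\cdot N^k\cdot V
\end{equation}
for every subvariety $V\subset X$ of dimension $d\ge k$, including $V=X$. Then
$$
H^j(X,K_X\otimes M)=0\qquad\text{for }\ j\ge k.
$$
\end{theorem}

The right hand side of \eqref{star} is the term that bounds the $k$-th cohomology in the algebraic Morse inequalities of Trapani, Siu and Demailly \cite{Tra95,Dem12}. Those inequalities concern high powers of $M$, whereas Theorem \ref{thm:nakai} concerns $M$ itself. Partial ampleness of $M$ alone does not imply such a statement \cite{Ott12}.

The analytic input for both theorems is the numerical criterion of Datar and Pingali \cite{DP21} for generalised Monge--Amp\`ere equations, which builds on work of G.~Chen \cite{Che21}. We use it to convert the identity $L^{\nu(L)+1}\equiv 0$ into a pointwise bound for curvature eigenvalues.

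\subsection{Stein complements and canonical extensions}

The boundary of a Stein complement need not be nef \cite[Prop.1.4]{HP21}. Nevertheless the Stein property restricts the algebraic cohomology.

\begin{theorem}\label{thm:stein}
Let $U$ be a smooth quasi-projective variety of dimension $n\ge 3$. If $U$ is Stein, then $\cd(U)\le n-2$.
\end{theorem}

The bound is attained for $n=3$ and $n=4$, and Serre's example shows that it fails for $n=2$. It implies that formal sections of vector bundles along the boundary are algebraic (Corollary \ref{cor:formal}).

H\"oring and Peternell show that if a canonical extension of $M$ is Stein, the tautological class $\zeta_M$ on $\PP(T_M)$ is generically nef \cite[Thm.6.1]{HP21}. They conjecture that $\zeta_M$ is never generically nef if $M$ is simply connected with trivial canonical bundle \cite[Conj.1.15]{HP21}, and they confirm this for K3 surfaces of Picard number one. The conjecture fails in Picard number three.

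\begin{proposition}\label{prop:K3}
There is a projective K3 surface $M$ such that $\zeta_M\cdot H_1\cdot H_2>0$ for all ample divisors $H_1,H_2$ on $\PP(T_M)$.
\end{proposition}

\subsection{Future directions}

These results fall short of a full solution of \cite[Problem 1.5]{HP21}. We give no sufficient condition for the Stein property beyond affineness; for such conditions on affine bundles see \cite{GW20,Mul22,Tak26}. Problem \ref{problem} remains open when $Y$ is not nef. We also do not know the optimal bound in Theorem \ref{thm:stein} for $n\ge 5$.

\section{Preliminaries}

The ground field is $\C$. Varieties and subvarieties are irreducible and reduced. The word \emph{affine} and all coherent cohomology groups refer to the algebraic structure. For positivity we follow \cite{Laz04}; in particular $\PP(\sE)$ is the bundle of one-dimensional quotients of $\sE$.

The cohomological dimension of a scheme is the maximum of the cohomological dimensions of its reduced irreducible components. It does not increase on passing to a closed subscheme \cite[III, \S3]{Har70}.

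\begin{definition}
Let $X$ be a projective variety of dimension $n$, let $H$ be an ample divisor, and let $L$ be a nef $\R$-divisor. The \emph{numerical dimension} of $L$ is
$$
\nu(L):=\max\{k \mid L^k\cdot H^{n-k}>0\}.
$$
A subvariety $Z\subset X$ is \emph{$L$-null} if $\dim Z>0$ and $L^{\dim Z}\cdot Z=0$.
\end{definition}

The number $\nu(L)$ does not depend on $H$. Since $CH-L$ is nef for $C\gg0$, we have $L^k\cdot H^{n-k}>0$ for all $k\le\nu(L)$. We recall some standard properties.

\begin{lemma}\label{lem:nu}
Let $L$ be a nef $\R$-divisor on a projective variety $X$ of dimension $n$, and set $\nu:=\nu(L)$.
\begin{enumerate}
\item For every subvariety $V\subset X$ one has $\nu(L|_V)\le\nu$.
\item If $\rho:X'\to X$ is a projective resolution, then $\nu(\rho^*L)=\nu$, and $c_1(\rho^*L)^{\nu+1}=0$ in $H^*(X',\R)$.
\item If $X$ is smooth and $L=\sum a_iD_i$ with prime divisors $D_i$ and $a_i>0$, then $\nu(L|_{D_i})\le\nu-1$ for all $i$.
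\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $m\gg0$ the variety $V$ is a component of a proper intersection of members of $|mH|$. The other components contribute non-negatively to products of nef classes.

(2) Let $A$ be ample on $X'$. For $C\gg0$ both $CA-\rho^*H$ and $C\rho^*H-A$ are big, which gives the first claim. Assume $\nu<n$, and choose K\"ahler forms $\omega_\varepsilon$ in the classes $\rho^*L+\varepsilon A$. The masses of the positive forms $\omega_\varepsilon^{\nu+1}$ tend to $(\rho^*L)^{\nu+1}\cdot A^{n-\nu-1}=0$. So these forms tend to zero as currents, and so do their classes.

(3) This is clear if $\nu=n$. Otherwise $0=L^{\nu+1}\cdot H^{n-\nu-1}=\sum a_i\,L^\nu\cdot H^{n-\nu-1}\cdot D_i$, and every summand is non-negative.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $X$ be a projective variety, let $Y$ be an effective Cartier divisor, and set $U:=X\setminus Y$. Let $W\subset X$ be the common zero set of sections $f_1,\dots,f_q$ of ample line bundles. If $U\cap W$ is affine, then $\cd(U)\le q$.
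\end{lemma}

\begin{proof}
Set $U_i:=U\cap\{f_1=\dots=f_i=0\}$. It suffices to show that $\cd(U_{i-1})\le\cd(U_i)+1$.

Let $\sF$ be coherent on $U_{i-1}$, and let $A$ be the line bundle of which $f_i$ is a section. The kernel and the cokernel of
$$
f_i:\sF\otimes A^m\to\sF\otimes A^{m+1}
$$
are supported on $U_i$. So this map is injective on $H^j$ for $j>\cd(U_i)+1$. In the limit over $m$ we obtain an injection
$$
H^j(U_{i-1},\sF)\hookrightarrow H^j(U_{i-1}\setminus U_i,\sF).
$$
The scheme $U_{i-1}\setminus U_i$ is the locus where a section of a line bundle on an affine scheme does not vanish. Hence it is affine, and the right hand side is zero.
\end{proof}

The next lemma is the case $\cd=0$ of Theorem \ref{thm:cd}. It combines Nakamaye's theorem with an argument of Goodman.

\begin{lemma}\label{lem:affine}
Let $X$ be a projective variety, and let $Y$ be a nef effective Cartier divisor that contains all $Y$-null subvarieties. Then $X\setminus Y$ is affine.
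\end{lemma}

\begin{proof}
The augmented base locus of a nef divisor on a projective variety is the union of its null subvarieties; see \cite{Nak00}, and \cite[Thm.1.4]{Bir17} for singular varieties. Thus there are $m>0$ and an ample divisor $A$ such that the base ideal $\mathfrak b$ of $|mY-A|$ is cosupported in $Y$.

Let $\mu:X'\to X$ be the blow-up of $\mathfrak b$, and write $\mathfrak b\cdot\sO_{X'}=\sO_{X'}(-E)$. Then $\mu^*(mY-A)-E$ is nef, and $a\mu^*A-E$ is ample for $a\gg0$. So for $b\ge0$ the divisor
$$
(am+b)\mu^*Y-(a+1)E=a\bigl(\mu^*(mY-A)-E\bigr)+(a\mu^*A-E)+b\mu^*Y
$$
is ample. For $b\gg0$ it is effective with support $\mu^{-1}(Y)$. Its complement is isomorphic to $X\setminus Y$.
\end{proof}

\section{Vanishing theorems}

In this section $X$ is a projective manifold of dimension $n$. We identify $\R$-divisors with their classes in $H^{1,1}(X,\R)$.

\subsection{From intersection numbers to eigenvalues}

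We use the following special case of the theorem of Datar and Pingali.

\begin{theorem}[{\cite[Thm.1.3]{DP21}}]\label{thm:DP}
Let $\beta$ be a K\"ahler form and $\alpha$ a K\"ahler class on $X$. Let $1\le k\le n-1$ and $c>0$. Assume that
$$
\binom nd\,\alpha^d\cdot V>c\,\binom{n-k}{n-d}\,\alpha^{d-k}\cdot[\beta]^k\cdot V
$$
for every subvariety $V\subset X$ of dimension $d$ with $k\le d\le n$. Then there is a K\"ahler form $\omega\in\alpha$ such that
$$
\omega^n=c\,\omega^{n-k}\wedge\beta^k+f\beta^n,
$$
where $f$ is the positive constant determined by integration over $X$.
\end{theorem}

Given K\"ahler forms $\omega$ and $\beta$, we write $\lambda_1\ge\dots\ge\lambda_n>0$ for the eigenvalues of $\beta$ with respect to $\omega$. They are functions on $X$.

\begin{lemma}\label{lem:eigen}
Let $1\le k\le n$, and let $P$ and $N$ be ample $\R$-divisors that satisfy the hypothesis \eqref{star} of Theorem \ref{thm:nakai}. Then there are K\"ahler forms $\omega\in P$ and $\beta\in N$ such that $\lambda_1\cdots\lambda_k<1$ at every point of $X$.
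\end{lemma}

\begin{proof}
Choose any K\"ahler form $\beta\in N$. If $k=n$, Yau's theorem \cite{Yau78} gives a K\"ahler form $\omega\in P$ with $\omega^n=f\beta^n$, where $f=P^n/N^n>1$.

Assume $k<n$, and set $c:=\binom nk$. Since $\binom nk\binom{n-k}{n-d}=\binom nd\binom dk$, the hypothesis of Theorem \ref{thm:DP} is exactly \eqref{star}. For the resulting form $\omega$ we have
$$
\lambda_1\cdots\lambda_k\le\sum_{i_1<\dots<i_k}\lambda_{i_1}\cdots\lambda_{i_k}
=\binom nk\frac{\omega^{n-k}\wedge\beta^k}{\omega^n}<1. \qedhere
$$
\end{proof}

\begin{proposition}\label{prop:eigen}
Let $A$ be an ample and $L$ a nef $\R$-divisor, with $\nu:=\nu(L)<n$. For every $\eta>0$ there are K\"ahler forms $\omega$ and $\beta$ such that $[\omega]-[\beta]=A-L$ and $\lambda_{\nu+1}<\eta$ at every point of $X$.
\end{proposition}

\begin{proof}
Set $k:=\nu+1$, and choose $C>0$ such that $CA-L$ is nef. Let $V$ be a subvariety of dimension $d\ge k$. Then
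$$
L^i\cdot A^{d-i}\cdot V\le C^i\,A^d\cdot V\quad\text{for } i<k,
\qquad L^k\cdot A^{d-k}\cdot V=0,
$$
where the equality is Lemma \ref{lem:nu}(1). Hence for $\varepsilon>0$ we have
$$
(L+\varepsilon A)^k\cdot A^{d-k}\cdot V\le\bigl((C+\varepsilon)^k-C^k\bigr)\,A^d\cdot V.
$$
The factor on the right does not depend on $V$. Fix $\varepsilon$ so small that this factor is less than $2^{-n}\eta^k$. Then
$$
P:=(1+\varepsilon)A,\qquad N:=\eta^{-1}(L+\varepsilon A)
$$
satisfy \eqref{star}. Let $\omega\in P$ and $\beta'\in N$ be given by Lemma \ref{lem:eigen}, and set $\beta:=\eta\beta'$. Then $[\omega]-[\beta]=A-L$. The eigenvalues of $\beta$ satisfy $\lambda_k^k\le\lambda_1\cdots\lambda_k<\eta^k$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:vanishing} and \ref{thm:nakai}}

Let $M$ be a line bundle, and let $\theta$ be a smooth closed real $(1,1)$-form representing $c_1(M)$. By the $\partial\bar\partial$-lemma, $\theta$ is the Chern form of a hermitian metric on $M$. Let $\gamma_1,\dots,\gamma_n$ be the eigenvalues of $\theta$ with respect to some K\"ahler metric. By the Bochner--Kodaira--Nakano inequality \cite[Ch.4]{Dem12}, the group $H^j(X,\Omega_X^p\otimes M)$ vanishes provided that
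\begin{equation}\label{BKN}
\sum_{i\in I\cap J}\gamma_i-\sum_{i\notin I\cup J}\gamma_i>0
\end{equation}
at every point, for all $I,J\subset\{1,\dots,n\}$ with $|I|=p$ and $|J|=j$.

\begin{proof}[Proof of Theorem \ref{thm:nakai}]
Take $\omega$ and $\beta$ from Lemma \ref{lem:eigen}, and set $\theta:=\omega-\beta$. With respect to the metric $\beta$ we have $\gamma_i=\lambda_i^{-1}-1$, so $\gamma_1\le\dots\le\gamma_n$. The inequality of arithmetic and geometric means gives
$$
\gamma_1+\dots+\gamma_k\ge k\,(\lambda_1\cdots\lambda_k)^{-1/k}-k>0.
$$
Hence any sum of at least $k$ of the $\gamma_i$ is positive. This is \eqref{BKN} for $p=n$ and $j\ge k$.
\end{proof}

For forms of arbitrary type we change the metric, as in the proof of Girbau's vanishing theorem \cite{Gir76}.

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
We may assume $\nu:=\nu(L)<n$. Set $t:=2n$, and choose $\eta>0$ such that
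$$
\frac{1-\eta}{1+t\eta}>1-\frac1t.
$$
Take $\omega$ and $\beta$ from Proposition \ref{prop:eigen}, and set $\theta:=\omega-\beta$. With respect to the K\"ahler metric $\omega+t\beta$ the eigenvalues of $\theta$ are
$$
\gamma_i=\frac{1-\lambda_i}{1+t\lambda_i}.
$$
Thus $-1/t<\gamma_i<1$ for all $i$, and $\gamma_i>1-1/t$ for $i>\nu$.

Let $|I|=p$ and $|J|=j$ with $p+j>n+\nu$. Set $a:=|I\cap J|$ and $b:=n-|I\cup J|$. Then $a-b=p+j-n\ge\nu+1$. The left hand side of \eqref{BKN} is therefore at least
$$
(a-\nu)\Bigl(1-\frac1t\Bigr)-\frac\nu t-b=(a-b-\nu)-\frac at\ge\frac12. \qedhere
$$
\end{proof}

\subsection{Consequences}

Let now $A$ be an ample and $L$ a nef Cartier divisor. By Serre duality, Theorem \ref{thm:vanishing} gives
\begin{equation}\label{dual}
H^j(X,\sO_X(L-A))=0\qquad\text{for }\ j<n-\nu(L).
\end{equation}

\begin{corollary}\label{cor:lefschetz}
Let $L$ be a nef divisor, and let $A\subset X$ be any effective ample divisor. The restriction map
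$$
H^j(X,\sO_X(L))\to H^j(A,\sO_A(L))
$$
is bijective for $j<n-\nu(L)-1$ and injective for $j=n-\nu(L)-1$. In particular $L$ and $L|_A$ have the same section ring if $\nu(L)\le n-2$.
\end{corollary}

\begin{proof}
Apply \eqref{dual} to the restriction sequences of $L$ and its multiples.
\end{proof}

\begin{corollary}\label{cor:fujita}
Let $A$ be an ample divisor and $\sF$ a coherent sheaf on $X$. There is an integer $a_0$ such that
$$
H^j(X,\sF(aA+N-L))=0
$$
for all $a\ge a_0$, all nef divisors $N$ and $L$, and all $j>\nu(L)$.
\end{corollary}

\begin{proof}
Choose a possibly infinite left resolution of $\sF$ whose $i$-th term is a finite sum of copies of $\sO_X(-b_iA)$. Choose $a_0$ such that $(a_0-b_i)A-K_X$ is ample for $0\le i\le n$. After twisting by $aA+N-L$, these terms have no cohomology in degrees $>\nu(L)$ by Theorem \ref{thm:vanishing}. Splitting the resolution into short exact sequences gives the claim.
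\end{proof}

Next we compute the first group that \eqref{dual} does not control.

\begin{proposition}\label{prop:growth}
Let $A$ be an ample and $L$ a nef divisor. Assume that $\nu:=\nu(L)>0$, and set $q:=n-\nu$. Then, as $m\to\infty$,
$$
h^q(X,\sO_X(mL-A))=\frac{(-1)^q\,m^\nu}{\nu!}\int_X L^\nu\,e^{-A}\,\td(X)+O(m^{\nu-1}).
$$
\end{proposition}

\begin{proof}
The groups in degree $j<q$ vanish by \eqref{dual}. For $j>q$, Fujita's estimate for nef divisors \cite[Thm.1.4.40]{Laz04} gives $h^j(X,\sO_X(mL-A))=O(m^{n-j})=O(m^{\nu-1})$. Hence
$$
h^q(X,\sO_X(mL-A))=(-1)^q\chi(X,\sO_X(mL-A))+O(m^{\nu-1}).
$$
We conclude by Riemann--Roch, since $c_1(L)^{\nu+1}=0$ by Lemma \ref{lem:nu}(2).
\end{proof}

If $A$ is replaced by a large multiple, the coefficient of $m^\nu$ is positive. Then $H^\nu(X,\sO_X(K_X+A-mL))\ne0$ for $m\gg0$. So the bound in Theorem \ref{thm:vanishing} cannot be lowered.

\section{Complements of nef divisors}

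In this section $X$ is a projective variety of dimension $n$, and $Y$ is a nef effective Cartier divisor. We set $U:=X\setminus Y$ and
$$
\delta:=\max\{\dim V-\nu(Y|_V)\mid V\subset X\ \text{a subvariety},\ V\cap U\ne\emptyset\}.
$$
We fix an embedding $X\subset\PP^r$ with hyperplane class $H$.

\subsection{The upper bound}

The idea of controlling higher cohomology by positivity on complete intersections is taken from K\"uronya \cite{Kur13}. The difficulty is that a complete intersection has subvarieties that are not cut out by subvarieties of $X$. We exclude null subvarieties of this kind by degenerating to unions of hyperplanes.

\begin{proposition}\label{prop:ci}
There are forms $F_1,\dots,F_\delta$ of degree $n$ on $\PP^r$ such that no $Y$-null subvariety of $X\cap\{F_1=\dots=F_\delta=0\}$ meets $U$.
\end{proposition}

\begin{proof}
For $\delta=0$ this is the definition of $\delta$, so let $\delta\ge1$. Let $\Pi:=|\sO_{\PP^r}(n)|^\delta$ be the space of tuples $F=(F_1,\dots,F_\delta)$, and let $W_F\subset X$ be the zero set of $F$. Suppose that every $W_F$ contains a $Y$-null subvariety that meets $U$.

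\emph{Step 1. A family of null subvarieties.}
The Hilbert scheme of $X$ has countably many components, and $\C$ is uncountable. So there is a projective variety $T\subset\Pi\times\operatorname{Hilb}(X)$ that surjects onto $\Pi$ and has the following property. For a general point $(F,[Z])\in T$, the scheme $Z$ is a $Y$-null subvariety of $W_F$ that meets $U$.

Let $\mathcal Z\subset T\times X$ be the universal family. It is flat over $T$ with irreducible general fibre. Hence $\mathcal Z$ is irreducible, and all fibres $Z_t$ have the same pure dimension $e\ge1$. For every $t=(F,[Z_t])\in T$ we have $Z_t\subset W_F$ as sets, and $Y^e\cdot Z_t=0$. Since $Y$ is nef, \emph{every} irreducible component of $Z_t$ is $Y$-null.

Let $I\subset\Pi\times X$ and $V\subset X$ be the images of $\mathcal Z$. Then $V$ meets $U$, and $\dim I\ge\dim\Pi+1$. For $x\in V$ let $\Pi_x\subset\Pi$ be the space of tuples that vanish at $x$, and let $I_x\subset\Pi_x$ be the fibre of $I\to V$. We record two facts, valid for every $x\in V$.
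\begin{itemize}
\item[(a)] The set $I_x$ is closed and non-empty. Its codimension in $\Pi_x$ is at most $n-1$, because $\dim I_x\ge\dim I-\dim V\ge\dim\Pi+1-n$.
\item[(b)] For every $F\in I_x$ there is a $Y$-null subvariety of $V\cap W_F$ through $x$.
\end{itemize}

\emph{Step 2. Choice of the point.}
We claim that there are non-zero linear forms $\ell_1,\dots,\ell_\delta$ and a point $x$ of
$$
V_0:=V\cap\{\ell_1=\dots=\ell_\delta=0\}
$$
that lies on no $Y$-null subvariety of $V_0$.

If $\dim V\le\delta$, take any $x\in V$ and general linear forms that vanish at $x$. Then $V_0$ is finite.

If $\dim V>\delta$, take general linear forms. By Bertini's theorem $V_0$ is a variety of dimension $\dim V-\delta$. As $V$ meets $U$, this dimension is at most $\nu(Y|_V)$. Hence
$$
Y^{\dim V_0}\cdot V_0=Y^{\dim V-\delta}\cdot H^\delta\cdot V>0,
$$
so $Y|_{V_0}$ is nef and big. By Kodaira's lemma all $Y$-null subvarieties of $V_0$ lie in a proper closed subset. We choose $x$ outside this subset.

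\emph{Step 3. The degeneration.}
Choose a linear form $g$ with $g(x)\ne0$. Let $\Lambda_i\simeq\PP^{n-1}$ be the linear system spanned by the forms $\ell_i^jg^{n-j}$ with $1\le j\le n$. Set
$$
\Lambda:=\Lambda_1\times\dots\times\Lambda_\delta\subset\Pi_x.
$$
The space $\Pi_x$ is a product of projective spaces, with hyperplane classes $h_1,\dots,h_\delta$. By (a), the class of some component of $I_x$ is a non-zero combination, with non-negative coefficients, of monomials in the $h_i$ of degree at most $n-1$. Each of these monomials is non-zero on $\Lambda$. Therefore $I_x\cap\Lambda$ contains a point $F$.

By (b) there is a $Y$-null subvariety $Z\subset V\cap W_F$ through $x$. Each $F_i$ is a binary form in $\ell_i$ and $g$, so its zero set is a union of hyperplanes. The only one of them that contains $x$ is $\{\ell_i=0\}$. Since $Z$ is irreducible we obtain $Z\subset V_0$. This contradicts Step 2.
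\end{proof}

\begin{corollary}\label{cor:upper}
One has $\cd(U)\le\delta$.
\end{corollary}

\begin{proof}
Let $W$ be the zero set given by Proposition \ref{prop:ci}. Lemma \ref{lem:affine} applies to every irreducible component of $W$ that meets $U$. So $U\cap W$ is affine, and we conclude by Lemma \ref{lem:cut}.
\end{proof}

\subsection{The lower bound}

The subvariety that computes $\delta$ may be singular even if $X$ is smooth. The following estimate will allow us to descend cohomology classes from a resolution.

\begin{lemma}\label{lem:estimate}
Assume that $\nu:=\nu(Y)>0$. For a coherent sheaf $\sG$ on $X$ and $a\in\Z$ set
$$
b_\sG(a):=\limsup_{m\to\infty}\ m^{-\nu}\sum_i h^i(X,\sG(mY-aH)).
$$
Assume that the support of $\sG$ has dimension at most $e$. If $e<\nu$, then $b_\sG=0$. If $e\ge\nu$, then $b_\sG$ is finite, and $b_\sG(a)=O(a^{e-\nu})$ as $a\to+\infty$.
\end{lemma}

\begin{proof}
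We first note that $\chi(X,\sF(mY))=O(m^\nu)$ for every coherent sheaf $\sF$. Indeed, the Grothendieck group of coherent sheaves is generated by the classes $R\rho_*\sO_{Z'}$, where $\rho:Z'\to Z$ is a resolution of a subvariety $Z\subset X$. For these classes the estimate follows from Riemann--Roch and Lemma \ref{lem:nu}(1),(2).

If $e<\nu$, the lemma holds because each $h^i$ is $O(m^e)$. For $e\ge\nu$ we use induction on $e$. By Fujita's vanishing theorem \cite[Thm.1.4.35]{Laz04} there is an $a_0<0$ such that $\sG(mY-a_0H)$ has no higher cohomology for any $m\ge0$. By the first paragraph, $b_\sG(a_0)$ is finite.

A general hyperplane gives an exact sequence
$$
0\to\sG(-H)\to\sG\to\sG'\to0,
$$
where the support of $\sG'$ has dimension at most $e-1$. The long exact sequence yields
$$
b_\sG(a+1)\le b_\sG(a)+b_{\sG'}(a),\qquad b_\sG(a)\le b_\sG(a+1)+b_{\sG'}(a).
$$
Summing these inequalities, starting from $a_0$, proves the claim.
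\end{proof}

\begin{proposition}\label{prop:lower}
One has $\cd(U)\ge n-\nu(Y)$.
\end{proposition}

\begin{proof}
Set $\nu:=\nu(Y)$ and $q:=n-\nu$. If $\nu=0$, then $Y$ is empty and $\cd(X)=n$. If $q=0$, there is nothing to prove. So we assume that $\nu$ and $q$ are positive.

Let $\pi:X'\to X$ be a projective resolution such that $D:=\pi^*Y=\sum a_iD_i$ has smooth components $D_i$. Set $U':=\pi^{-1}(U)$. Choose a divisor $A_0$ on $X'$ such that $A_0-D'$ is ample for each of the finitely many divisors $D'$ with $0\le D'\le D$. For $a\ge0$ set
$$
A_a:=A_0+a\pi^*H.
$$
Then all the divisors $A_a-D'$ are ample.

\emph{Step 1. For all $a,m\ge0$ the restriction map}
\begin{equation}\label{inj}
H^q(X',\sO_{X'}(mD-A_a))\to H^q(U',\sO_{U'}(-A_a))
\end{equation}
\emph{is injective.}

The target is the direct limit over $m$ of the groups on the left. We pass from $mD$ to $(m+1)D$ by adding one component at a time. So let $D_i\le D'\le D$. The kernel of
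$$
H^q(X',\sO_{X'}(mD+D'-D_i-A_a))\to H^q(X',\sO_{X'}(mD+D'-A_a))
$$
is a quotient of
$$
H^{q-1}\bigl(D_i,\sO_{D_i}(mD-(A_a-D'))\bigr).
$$
By Lemma \ref{lem:nu}(2),(3) we have
$$
\dim D_i-\nu(mD|_{D_i})\ge(n-1)-(\nu-1)=q.
$$
Hence this group vanishes by \eqref{dual}, applied on $D_i$.

\emph{Step 2. The size of the source of \eqref{inj}.}
By Proposition \ref{prop:growth} the limit
$$
c(a):=\lim_{m\to\infty}m^{-\nu}\,h^q(X',\sO_{X'}(mD-A_a))
$$
exists, and
$$
c(a)=\frac{Y^\nu\cdot H^q}{\nu!\,q!}\,a^q+O(a^{q-1}).
$$
The leading coefficient is positive by the definition of $\nu$.

\emph{Step 3. Descent to $X$.}
Set $\sG_j:=R^j\pi_*\sO_{X'}(-A_0)$. By the projection formula, the Leray spectral sequence of $\sO_{X'}(mD-A_a)$ has the terms
$$
E_2^{i,j}=H^i(X,\sG_j(mY-aH)).
$$
Consider the edge map
$$
\epsilon:H^q(X,\sG_0(mY-aH))\to H^q(X',\sO_{X'}(mD-A_a)).
$$
Its cokernel has dimension at most $\sum_{j\ge1}\dim E_2^{q-j,j}$. For $j\ge1$ the support of $\sG_j$ has dimension at most $n-1$. So Lemma \ref{lem:estimate} gives
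$$
\sum_{j\ge1}b_{\sG_j}(a)=O(a^{q-1}).
$$
By Step 2 we can fix $a$ such that this sum is less than $c(a)$. Then $\epsilon\ne0$ for $m\gg0$.

Choose a class $\xi$ with $\epsilon(\xi)\ne0$. By Step 1 the restriction of $\epsilon(\xi)$ to $U'$ is non-zero. The edge map commutes with restriction to $U$. Therefore $\xi|_U$ is a non-zero element of $H^q(U,\sG_0(-aH))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cd}]
Let $V$ be a subvariety that meets $U$. Then $Y|_V$ is a nef effective Cartier divisor, and $V\cap U$ is closed in $U$. Proposition \ref{prop:lower}, applied to $V$, gives
$$
\cd(U)\ge\cd(V\cap U)\ge\dim V-\nu(Y|_V).
$$
So $\cd(U)\ge\delta$. The opposite inequality is Corollary \ref{cor:upper}.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex:torsor}
Let $B$ be a projective manifold of dimension $g$, and let $H_B$ be an ample divisor on $B$. Consider an extension
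$$
0\to\sO_B\to\sE\to\sF\to0,
$$
where $\sF$ is a nef vector bundle. Then $Y:=\PP(\sF)$ is a nef divisor on $X:=\PP(\sE)$. Let $s$ be the largest integer such that the Segre class $s_s(\sF)=s_s(\sE)$ has non-zero degree with respect to $H_B$. Computing with the ample class $Y+H_B$ gives $\nu(Y)=\operatorname{rk}\sF+s$. Since $X\setminus Y\to B$ is an affine morphism, Theorem \ref{thm:cd} yields
$$
g-s\le\cd(X\setminus Y)\le g,
$$
whatever the extension class is.

For the canonical extension $Z_B$ of an abelian variety we have $\sF=T_B$ and $s=0$. So $\cd(Z_B)=g$, although $Z_B$ is biholomorphic to $(\C^*)^{2g}$ \cite[Prop.2.13]{GW20}.
\end{example}

\begin{example}
Proper subvarieties are needed in Theorem \ref{thm:cd}. Let $B$ be an elliptic curve, let $\sE_0$ be the non-split extension of $\sO_B$ by $\sO_B$, and let $\mathcal L$ be an ample line bundle. The divisor $Y:=\PP(\sO_B\oplus\mathcal L)$ on $X:=\PP(\sE_0\oplus\mathcal L)$ is nef and big, so $V=X$ contributes zero. The surface $V=\PP(\sE_0)$ contributes one, and indeed $\cd(X\setminus Y)=1$.
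\end{example}

\section{General Stein complements}

We now drop the nefness assumption. As in \cite[Lemma 3.6]{HP21} we restrict to surface sections. The additional step is to vary the polarisations. If no surface section is affine, this produces a divisor on the boundary that is numerically trivial on every boundary component.

\begin{proof}[Proof of Theorem \ref{thm:stein}]
Choose a smooth projective compactification $X$ of $U$ such that $Y:=X\setminus U$ is a simple normal crossing divisor, with components $Y_1,\dots,Y_s$. For a tuple $\mathbf H=(H_1,\dots,H_{n-2})$ of ample divisors consider the symmetric matrix
$$
Q(\mathbf H):=\bigl(Y_i\cdot Y_j\cdot H_1\cdots H_{n-2}\bigr)_{i,j}.
$$
Let $S$ be a general complete intersection of very ample multiples of the $H_l$. The curves $C_i:=Y_i\cap S$ are irreducible, and their intersection matrix is a positive multiple of $Q(\mathbf H)$.

The surface $S\cap U$ is Stein. Therefore $\bigcup C_i$ is connected and meets every curve on $S$. Moreover $Q(\mathbf H)$ is not negative definite. Otherwise $\bigcup C_i$ could be contracted to a normal point by Grauert's criterion, and all holomorphic functions on $S\cap U$ would be constant.

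Thus the largest eigenvalue $\lambda(\mathbf H)$ of $Q(\mathbf H)$ is non-negative. The off-diagonal entries of $Q(\mathbf H)$ are non-negative and $\bigcup C_i$ is connected. So by the Perron--Frobenius theorem $\lambda(\mathbf H)$ is simple and has an eigenvector with positive entries.

\emph{Case 1. One has $\lambda(\mathbf H)>0$ for some $\mathbf H$.}
Approximating the eigenvector, we find positive integers $a_i$ such that $\sum a_iC_i$ has positive degree on every $C_j$. It also has positive degree on all other curves, so it is ample by the Nakai--Moishezon criterion. Hence $S\cap U$ is affine, and Lemma \ref{lem:cut} gives $\cd(U)\le n-2$.

\emph{Case 2. One has $\lambda(\mathbf H)=0$ for all $\mathbf H$.}
We show that this is impossible. Every $Q(\mathbf H)$ is negative semidefinite. Fix an ample divisor $H$. Let $a=(a_i)$ be a vector of positive integers in the kernel of $Q(H,\dots,H)$, and set $D:=\sum a_iY_i$. The multilinear form
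$$
\varphi(H_1,\dots,H_{n-2}):=D^2\cdot H_1\cdots H_{n-2}
$$
is non-positive on tuples of ample divisors, and it vanishes at $(H,\dots,H)$.

Given $\mathbf H$, choose $c$ such that all $cH-H_l$ are ample. Substitute $cH=H_l+(cH-H_l)$ in the $l$-th argument of $\varphi(cH,\dots,cH)=0$. All terms of the expansion are non-positive, so $\varphi(\mathbf H)=0$. Since $Q(\mathbf H)$ is semidefinite, this implies $Q(\mathbf H)\,a=0$. In other words,
$$
D\cdot Y_i\cdot H_1\cdots H_{n-2}=0\qquad\text{for all } i.
$$
By multilinearity this holds for arbitrary divisors $H_l$. In particular
$$
D|_{Y_i}\cdot (H|_{Y_i})^{n-2}=0,\qquad (D|_{Y_i})^2\cdot (H|_{Y_i})^{n-3}=0.
$$
By the Hodge index theorem $c_1(D)$ vanishes in $H^2(Y_i,\Q)$ for every $i$.

The maps $H^2(X,\Q)\to H^2(Y,\Q)$ and $H^2(X,\Q)\to\bigoplus H^2(Y_i,\Q)$ have the same kernel \cite[Prop.8.2.7]{Del74}. So $c_1(D)$ comes from
$$
H^2_c(U,\Q)\simeq H_{2n-2}(U,\Q).
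$$
This group is zero, because $U$ is Stein and $2n-2>n$. Thus the non-zero effective divisor $D$ is numerically trivial, a contradiction.
\end{proof}

By Example \ref{ex:torsor} the bound is attained by $Z_B\times\mathbb A^1$ for an elliptic curve $B$, and by $Z_B$ for an abelian surface $B$.

\begin{corollary}\label{cor:formal}
Let $X$ be a projective manifold of dimension at least three, and let $Y\subset X$ be a hypersurface such that $X\setminus Y$ is Stein. Let $\hat X$ be the formal completion of $X$ along $Y$. For every vector bundle $\sE$ on $X$ the map
$$
H^0(X,\sE)\to H^0(\hat X,\hat\sE)
$$
is bijective.
\end{corollary}

\begin{proof}
By formal duality \cite[III, Thm.3.4]{Har70}, the map $H^i(X,\sE)\to H^i(\hat X,\hat\sE)$ is bijective for $i<\dim X-\cd(X\setminus Y)-1$. Now apply Theorem \ref{thm:stein}.
\end{proof}

\section{K3 surfaces}

\begin{proof}[Proof of Proposition \ref{prop:K3}]
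Let $M$ be a projective K3 surface whose N\'eron--Severi lattice is the orthogonal sum of a hyperbolic plane and $\langle-2\rangle$. Such a surface exists, and it has an elliptic fibration with a section $C_1$ and one reducible fibre $F=C_2+C_3$ \cite[Ch.11, Ch.14]{Huy16}. The $C_i$ are smooth rational curves, and
$$
C_i^2=-2,\qquad C_1\cdot C_2=1,\qquad C_1\cdot C_3=0,\qquad C_2\cdot C_3=2.
$$
They form a basis of $N^1(M)$. The dual basis is
$$
G_1=F,\qquad G_2=C_1+2F,\qquad G_3=C_1+2F-\tfrac12C_3,
$$
and its intersection matrix is
$$
(G_i\cdot G_j)=\begin{pmatrix}0&1&1\\1&2&2\\1&2&3/2\end{pmatrix}.
$$
The entries are non-negative, and their sum is $23/2$.

Let $\pi:\PP(T_M)\to M$ be the projection. Up to a positive factor, an ample class on $\PP(T_M)$ has the form $\zeta_M+\pi^*B$ with $B\in N^1(M)$. The quotient
$$
T_M|_{C_i}\to N_{C_i/M}\simeq\sO_{\PP^1}(-2)
$$
defines a lift of $C_i$ on which $\zeta_M$ has degree $-2$. Hence $B\cdot C_i>2$. So $B=\sum b_iG_i$ with all $b_i>2$.

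We have $\zeta_M^3=c_1^2(M)-c_2(M)=-24$ and $\zeta_M^2\cdot\pi^*B=c_1(M)\cdot B=0$. For two ample classes $\zeta_M+\pi^*B$ and $\zeta_M+\pi^*B'$ we therefore obtain
$$
\zeta_M\cdot(\zeta_M+\pi^*B)\cdot(\zeta_M+\pi^*B')=B\cdot B'-24>4\cdot\tfrac{23}2-24=22. \qedhere
$$
\end{proof}

\end{document}
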